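# Valette's rapid decay conjecture in rank two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove property RD for every uniform lattice in a real or non-archimedean semisimple group whose simple factors have rank at most two. The same holds for uniform lattices on all two-dimensional Euclidean buildings. Consequently these groups satisfy the Baum–Connes conjecture. Among the irreducible root systems of rank two, only $A_2$ was previously covered. The proof combines entropy inequalities for random triangles with the uniqueness of fillings in two-dimensional asymptotic cones.

## 1. Introduction

A countable group $\Gamma$ has *property RD* with respect to a length function $\ell$ if there is a polynomial $P$ such that
$$\|f*g\|_2\le P(r)\,\|f\|_2\|g\|_2$$
whenever $f,g$ are finitely supported and $f$ is supported in $\{\ell\le r\}$. For a finitely generated group, RD for some length function implies RD for the word length. RD passes to subgroups and to finite-index overgroups [J].

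The classical obstruction to RD is an amenable subgroup of superpolynomial growth. Using Olshanskii's embedding theorem [O], Sapir [S] constructed a 2-generated group without RD in which every amenable subgroup is cyclic and undistorted. So the absence of that obstruction does not imply RD. The central problem of the subject asks whether nonpositive curvature gives RD for lattices.

**Conjecture (Valette [V]).** A discrete group acting properly and cocompactly by isometries on a symmetric space or a Euclidean building has RD.

### Previous results

- Rank one follows from RD for hyperbolic groups (Haagerup [H], Jolissaint [J], de la Harpe [dH]).
- Ramagge, Robertson and Steger [RRS] treated buildings of types $\tilde A_1\times\tilde A_1$ and $\tilde A_2$. Boyer and Nguyen [BN] recently gave a new proof for $\tilde A_2$.
- Lafforgue [L1] treated $SL_3(\mathbb R)$ and $SL_3(\mathbb C)$.
- Chatterji [C] added $SL_3(\mathbb H)$ and $E_{6(-26)}$. She and Talbi [T] treated products of such factors.

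In all these results, every irreducible factor has rank one or type $A_2$. To my knowledge, no other type was known.

### New results

A metric space has *finite asymptotic Nagata dimension* if there are constants $c,N$ with the following property. For every $s\ge1$ the space has a cover by sets of diameter at most $cs$, such that each set of diameter at most $s$ meets at most $N$ members.

An isometric action of $\Gamma$ on $X$ is *uniformly proper* if, for some $\varepsilon_0>0$,
$$\sup_{p\in X}\#\{\gamma : d(p,\gamma p)\le\varepsilon_0\}<\infty .$$
Proper cocompact actions are uniformly proper.

**Theorem A.** Let $X_1,\dots,X_q$ be proper CAT(0) spaces with cocompact isometry groups, none containing an isometric copy of Euclidean 3-space. Suppose that $X=X_1\times\dots\times X_q$ has finite asymptotic Nagata dimension. Let $\Gamma$ act isometrically on each $X_j$, and suppose that the diagonal action on $X$ is uniformly proper. Then $\Gamma$ has RD with respect to $\ell(\gamma)=d(o,\gamma o)$, for any $o\in X$.

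**Corollary B.** Valette's conjecture holds for every finite product of symmetric spaces of noncompact type of rank at most two and locally finite Euclidean buildings of dimension at most two. The group may permute the factors.

The new cases include all uniform lattices in
$$Sp_4(\mathbb R),\ Sp_4(\mathbb C),\ SO(2,n+1),\ SU(2,n),\ Sp(2,n)\ \ (n\ge2),\quad SO^*(10),\ E_{6(-14)},\ G_{2(2)},\ G_2(\mathbb C).$$
They also include uniform lattices in $Sp_4(F)$ and $G_2(F)$ for every non-archimedean local field $F$, and in arbitrary finite products of these groups with the previously known ones. The buildings may be exotic, so the simple $\tilde C_2$-lattices of [LW] are covered.

**Corollary C.** The groups in Corollary B, and all their subgroups, satisfy the Baum–Connes conjecture without coefficients.

**Corollary D.** Let $G$ be a semisimple algebraic group over $\overline{\mathbb Q}$ whose simple factors have rank at most two. Every finitely generated subgroup of $G(\overline{\mathbb Q})$ without nontrivial unipotent elements has RD.

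The conjecture is not settled here for simple factors of rank three or more, such as $SL_4(\mathbb R)$.

### Method

Failure of RD produces random triangles with a large entropy *defect*. We glue two conditionally independent copies of a triangle along a side and cut the result along the other diagonal. This *flip* does not decrease the average defect.

In an asymptotic cone we measure the area of the *core* of a triangle, which is the part of its filling that no single side can predict. In dimension two, a flip does not increase the average core area. We choose a triangle that nearly maximizes defect minus a multiple of core area. Repeated flips around one vertex then nearly double the core area near that vertex at every step, while the total stays bounded. This is a contradiction.

Several ingredients have antecedents.

- Doubling a triangle across a side appears in [RRS, L1].
- Lemma 1 is an entropy version of the reductions to inner triangles in [L1, S].
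- The passage from norms to entropy is the duality of [CC].
- Conditionally independent copies are used as in [ZY].
- The penalized extremal argument is in the spirit of [GGMT].

## 2. The defect of a random triangle

Assume the hypotheses of Theorem A, and give $X$ the maximum of the factor metrics. All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information.

### 2.1 A discrete model

Choose $V_0\subset X$ containing $o$ and maximal subject to $d(v,\gamma v')\ge1$ for all distinct $v,v'\in V_0$ and all $\gamma\in\Gamma$. Put $V=\Gamma\times V_0$. The group $\Gamma$ acts freely on $V$. When measuring distances, we identify $v=(\gamma_v,v_0)\in V$ with $\gamma_vv_0\in X$.

Every point of $X$ is within distance $1$ of $V$. By uniform properness, a set of diameter at most $\min(\varepsilon_0,1/2)$ contains boundedly many elements of $V$. Since $X$ is proper, geodesic and cocompact, balls are covered by exponentially many such sets. Hence there is $C$ with
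$$\#\{v\in V: d(v,p)\le r\}\le e^{C(r+1)}\qquad(p\in X,\ r\ge0).\tag{1}$$

There are constants $L,N\ge1$ and, for each $w\ge1$, a map $\pi_w:X\to V$ such that
$$d(\pi_w(p),p)\le Lw,\qquad \pi_w\text{ takes at most }N\text{ values on each closed ball of radius }w.\tag{2}$$
To construct it, shrink the Nagata cover at scale $2w$ to a partition, and send each part to a nearby element of $V$. The map $\pi_w$ need not be equivariant.

### 2.2 Witnesses

A *configuration* is a random orbit $P=[v_1,\dots,v_m]\in\Gamma\backslash V^m$. Its diameter is the largest distance between two vertices that occurs with positive probability. A *point of $P$* is an equivariant function of the tuple $(v_1,\dots,v_m)$.

We often use the following consequence of freeness: if two subtuples share a vertex, then their orbits determine the orbit of their union.

A *witness* for a pair of vertices $u,v$ is a random variable $S$, jointly distributed with $P$, that determines $[u,v]$. A *predictor* from $S$ is an expression $\gamma_u\phi(S)$, where $\phi$ is any function with values in $X$ or in a factor $X_j$. The distance from a predictor to a point of $P$ is a well-defined random variable. We say that $S$ *predicts $c$ within $w$* if some predictor is almost surely within distance $w$ of $c$.

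If $S$ determines $[u,u']$, then it determines $\gamma_u^{-1}\gamma_{u'}$, so using $u'$ in place of $u$ gives the same predictors. If $S$ determines the orbit of a subtuple containing $u$, then every point of that subtuple is a predictor.

A *witnessed polygon* is a configuration $P$ with a cyclic order on its vertices and a witness $S_e$ for each side $e$. Its *defect* is
$$\delta(P)=2H(P)-\sum_e I(P;S_e).$$
This depends only on the laws of the pairs $(P,S_e)$.

Let $\Delta(r)$ be the supremum of $\delta(T)$ over witnessed triangles $T=[x,y,z]$ of diameter at most $r$. It is nondecreasing. Since $\delta(T)\le H(T\mid[x,y])+H(T\mid[x,z])$, (1) gives
$$0\le\Delta(r)\le 2C(r+1).\tag{3}$$

### 2.3 Three entropy lemmas

**Lemma 1 (moving vertices).** Let $T=[v_1,v_2,v_3]$ be a witnessed triangle, let $c$ be an $X$-valued point of $T$, and let $w\ge1$. For each $k$, put either $v_k'=v_k$ or
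$$v_k'=\gamma_{v_k}\pi_w(\gamma_{v_k}^{-1}c).$$
The second choice is allowed only if the witnesses of both sides at $v_k$ predict $c$ within $w$. In that case $d(v_k',c)\le Lw$.

Then $T'=[v_1',v_2',v_3']$ has witnesses for which
$$\delta(T')\ge\delta(T)-6\log N .$$
The witness of $v_j'v_k'$ determines both the old witness of $v_jv_k$ and the orbit $[v_j,v_k,v_j',v_k']$.

*Proof.* Let $S_i$ be the witness of the side opposite $v_i$. Put $a_k=[v_k,v_k']$ and $a=(a_1,a_2,a_3)$. The variables $T$ and $(T',a)$ determine each other. By (2), $H(a_k\mid S_i)\le\log N$ for $i\ne k$.

For $\{i,j,k\}=\{1,2,3\}$, put $S_i'=(S_i,a_j,a_k)$. Then
$$I(T;S_i)+2\log N\ \ge\ I(T;S_i')\ =\ I(T';S_i')+I(a;S_i'\mid T')\ \ge\ I(T';S_i')+H(a_j,a_k\mid T').$$
Sum over $i$ and apply Han's inequality
$$\sum_{j<k}H(a_j,a_k\mid T')\ge2H(a\mid T').$$
The lemma follows because $H(T)=H(T')+H(a\mid T')$. ∎

**Lemma 2.** If $\Delta(r)=O(\log r)$ as $r\to\infty$, then $\Gamma$ has RD.

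*Proof.* Let $f,g,h\ge0$ be finitely supported unit vectors in $\ell^2(\Gamma)$, with $f$ supported in $\{\ell\le r\}$ and $r\ge1$. We must bound
$$W=\sum_{\alpha,\beta}f(\alpha)g(\beta)h(\alpha\beta)$$
by a polynomial in $r$. Assume $W>0$, and choose $(\alpha,\beta)$ with probability $f(\alpha)g(\beta)h(\alpha\beta)/W$. Let $T=[x,y,z]$, where $x=(1,o)$, $y=(\alpha,o)$ and $z=(\alpha\beta,o)$. Use $\alpha$, $\beta$ and $\alpha\beta$ as the witnesses. Then
$$H(T)=\log W-\mathbb E\log f(\alpha)-\mathbb E\log g(\beta)-\mathbb E\log h(\alpha\beta).$$
Gibbs' inequality gives $H(\alpha)\le-\mathbb E\log f(\alpha)^2$, and similarly for the other two sides. Hence $\delta(T)\ge2\log W$.

Both sides at $z$ predict $x$ within $r$. Move $z$ by Lemma 1, with $c=x$ and $w=r$. This gives
$$2\log W\le\Delta((L+1)r)+6\log N.\qquad∎$$

We now define the two steps of a flip.

*Doubling.* Let $T=[x,y,z]$ be a witnessed triangle. Sample $S_{xy}$, and then sample two conditionally independent copies $T=[x,y,z]$ and $\tilde T=[x,y,\tilde z]$ given $S_{xy}$. They have the same side $[x,y]$, so they glue to a quadrilateral $Q=[x,z,y,\tilde z]$. Given $Q$, sample four witnesses independently: $S_{xz},S_{yz}$ from their conditional laws given $T$, and $S_{x\tilde z},S_{y\tilde z}$ from the same conditional laws given $\tilde T$.

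*Cutting.* Let $Q=[x,z,y,\tilde z]$ be any witnessed quadrilateral whose witnesses are conditionally independent given $Q$. Put $T_1=[x,z,\tilde z]$ and $T_2=[y,z,\tilde z]$. The old sides keep their witnesses. The new side $z\tilde z$ receives the witness
$$R_1=(T_2,S_{yz},S_{y\tilde z})\ \text{ in }T_1,\qquad R_2=(T_1,S_{xz},S_{x\tilde z})\ \text{ in }T_2.$$
Thus the new side of each triangle knows the whole of the other triangle.

**Lemma 3.** Doubling gives $\delta(Q)\ge2\delta(T)$. Cutting gives $\delta(T_1)+\delta(T_2)\ge\delta(Q)$.

*Proof.* For doubling,
$$H(Q)=2H(T)-I(T;\tilde T)\ge2H(T)-I(T;S_{xy}).$$
The four side terms of $Q$ sum to $2I(T;S_{xz})+2I(T;S_{yz})$. This proves the first claim.

For cutting, the variable $Q$ is equivalent to $(T_1,T_2)$. Conditional independence gives
$$I(T_1;R_1)\le I(T_1;T_2)+I(Q;S_{yz}\mid T_2)+I(Q;S_{y\tilde z}\mid T_2),$$
and a symmetric bound for $I(T_2;R_2)$. Also $I(T_i;S)+I(Q;S\mid T_i)=I(Q;S)$ for any $S$. Adding these relations gives
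$$\delta(T_1)+\delta(T_2)\ge2H(T_1)+2H(T_2)-2I(T_1;T_2)-\sum_eI(Q;S_e)=\delta(Q).\qquad∎$$

## 3. Passing to the limit

Put $e_k=\Delta(2^k)-\Delta(2^{k-1})$ for $k\ge1$. By Lemma 2, it suffices to show that $(e_k)$ is bounded. **Until the end of Section 5, suppose that it is unbounded.**

### 3.1 Choice of scales

Choose $m_n$ with $e_{m_n}\ge n$. By (3), some $k_n\ge m_n$ maximizes $3^{-k}e_k$ over $k\ge m_n$. Put $r_n=2^{k_n}$ and $D_n=e_{k_n}$. Then $D_n\to\infty$, $r_n\to\infty$, and $e_{k_n+i}\le3^iD_n$ for all $i\ge0$.

Fix a nonprincipal ultrafilter $\omega$. Constructions on sequences need only be specified for $\omega$-almost every $n$. For $t>0$ put
$$\psi(t)=\lim_\omega\frac{\Delta(tr_n)-\Delta(r_n)}{D_n}.$$
With $b=\log_23$, which is less than $2$, we have
$$\psi(1/2)=-1,\qquad \psi(t)\le5t^{b}\quad(t>0).\tag{4}$$
Indeed, $\psi(t)\le0$ for $t\le1$. For $2^{i-1}<t\le2^i$ with $i\ge1$, we have $\psi(t)\le3+\dots+3^i\le5\cdot3^{i-1}$.

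### 3.2 Models

A *term* is a formal expression built from vertex symbols by repeatedly taking midpoints. There are countably many terms. A term $\tau$ defines a point $\tau^j(P)$ of a configuration $P$ in each factor $X_j$.

A sequence $P=(P_n)$ of configurations with $m$ vertices is *bounded* if $\operatorname{diam}P_n\le Kr_n$ for some $K$. It is *homogeneous* if it is bounded and, for all $j,\tau,\tau'$, there is a number $d_j(\tau,\tau')$ with
$$\lim_\omega\big\|\,r_n^{-1}d\big(\tau^j(P_n),\tau'^j(P_n)\big)-d_j(\tau,\tau')\big\|_\infty=0.$$
The $j$-th *model* $M_j(P)$ is the metric completion of the set of terms under the pseudometric $d_j$.

Choose one tuple in the support of each $P_n$. This identifies $M_j(P)$ with the closed convex hull of $m$ points in an asymptotic cone of $X_j$. In particular, $M_j(P)$ is a complete separable CAT(0) space. The model of a subtuple is the closed convex hull of its vertices in $M_j(P)$.

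**Lemma 4.** Let $P_n$ be witnessed polygons, and let $(P_n^+)$ be a bounded sequence of configurations with $P_n^+$ determined by $P_n$. After conditioning on suitable events determined by $P_n$, the sequence $(P_n^+)$ is homogeneous, and $\delta(P_n)$ has decreased by at most $o(D_n)$.

*Proof.* Enumerate the triples $(j,\tau,\tau')$. Let $Z_n$ record the first $l_n$ of the corresponding normalized distances, rounded down to multiples of $1/l_n$. It takes at most $(Kl_n+1)^{l_n}$ values. Let $l_n\to\infty$ so slowly that $H(Z_n)=o(D_n)$.

Since $Z_n$ is a function of $P_n$,
$$H(P_n\mid Z_n)=H(P_n)-H(Z_n),\qquad I(P_n;S\mid Z_n)\le I(P_n;S).$$
So the average conditional defect is at least $\delta(P_n)-2H(Z_n)$. Condition on a value of $Z_n$ that achieves at least this average. ∎

This conditioning preserves conditional independence of witnesses given $P_n$.

### 3.3 Error functions

Let $P$ be homogeneous, and let $S=(S_n)$ be witnesses for a fixed pair $u,v$. Define
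$$\kappa_S^j(\tau)=\inf_{(p_n)}\ \lim_\omega\ r_n^{-1}\big\|d(p_n,\tau^j(P_n))\big\|_\infty,$$
where $p_n$ ranges over predictors from $S_n$ in $X_j$. By homogeneity, this *error function* is 1-Lipschitz for $d_j$, so it extends to $M_j(P)$. The following properties are immediate from the definitions.

- **(E1)** If $S$ determines the orbit of a subtuple containing $u,v$, then $\kappa^j_S$ vanishes on the model of that subtuple.
- **(E2)** If a witness $S'$ for $u',v'$ determines both $S$ and $[u,v,u',v']$, then $\kappa^j_{S'}\le\kappa^j_S$.
- **(E3)** On the model of a subtuple containing $u,v$, the function $\kappa^j_S$ depends only on the joint law of $S$ and that subtuple.
- **(E4)** Conditioning a homogeneous sequence on events of positive probability preserves its models and does not increase its error functions.

A *state* is a homogeneous sequence $T=[x,y,z]$ of witnessed triangles. We write $\kappa^j_{xy},\kappa^j_{xz},\kappa^j_{yz}$ for its error functions, and define
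$$\operatorname{val}(T)=\lim_\omega\frac{\delta(T_n)-\Delta(r_n)}{D_n}\in[-\infty,\infty).$$
There is a state with $\operatorname{val}\ge0$. To obtain one, apply Lemma 4 to triangles of diameter at most $r_n$ and defect at least $\Delta(r_n)-1$.

**Lemma 5.** Let $T$ be a state and $s>0$. Suppose that each $M_j(T)$ contains a point where all three error functions are less than $s$. Then $\operatorname{val}(T)\le\psi(2Ls)$.

*Proof.* By density we may take these points to be terms. Together they define an $X$-valued point $c_n$ of $T_n$. For $\omega$-almost every $n$, all three witnesses predict $c_n$ within $sr_n$. Moving all three vertices by Lemma 1 gives
$$\delta(T_n)\le\Delta(2Lsr_n)+6\log N.$$
Now use $D_n\to\infty$. ∎

## 4. The core of a triangle

We use the integral currents of Ambrosio and Kirchheim [AK]. For a current $\sigma$, we write $\|\sigma\|$ for its mass measure, $\mathbf M(\sigma)$ for its total mass, and $\sigma|_U$ for its restriction to a Borel set $U$. We need four known facts.

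1. For a proper cocompact CAT(0) space, the asymptotic rank equals the largest dimension of a flat ([K]; see [W2, §3]). So no asymptotic cone of $X_j$ contains a bi-Lipschitz copy of a compact subset of $\mathbb R^3$ of positive measure.
2. An integral 3-current is a countable sum of pushforwards of integer-valued $L^1$ densities under bi-Lipschitz maps from compact subsets of $\mathbb R^3$ [AK, §4].
3. In a complete CAT(0) space, every integral $k$-cycle $Z$, with $k\ge1$, bounds an integral current of mass at most $C_k\mathbf M(Z)^{(k+1)/k}$. The constant $C_k$ depends only on $k$ [W1].
4. Let $\sigma$ be integral and put $m(t)=\|\sigma\|(\bar B(c,t))$. For almost every $t<d(c,\operatorname{spt}\partial\sigma)$, the restriction $\sigma|_{\bar B(c,t)}$ is integral, and its boundary has mass at most $m'(t)$ [AK, §5].

By facts 1 and 2, every integral 3-current in a model is zero. By fact 3, every integral 2-cycle is then zero. Therefore:

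> **(F)** In a model, each integral 1-cycle $Z$ has a unique integral filling. Its mass is at most $C_1\mathbf M(Z)^2$.

The rank hypothesis enters the proof only through (F).

Let $\sigma(x,y,z)$ be the filling of the oriented geodesic triangle $xyz$. By uniqueness, it is the current obtained by coning from a vertex. Its support is therefore compact and lies in the convex hull of $x,y,z$.

For a state $T$, define
$$U^j_T=\{p\in M_j(T):\ \kappa^j_{xy}(p),\ \kappa^j_{xz}(p),\ \kappa^j_{yz}(p)>0\}.$$
The *core measure* $\mu^j_T$ is the restriction of $\|\sigma(x,y,z)\|$ to $U^j_T$. The *core area* is
$$A(T)=\sum_j\mu^j_T(M_j(T))<\infty.$$
We also record two quantities at the first vertex $x$:
$$h_j(T)=\kappa^j_{yz}(x),\qquad m_j(T,\rho)=\mu^j_T(B(x,\rho)),$$
where $B$ denotes an open ball.

**Lemma 6.** Put $\theta=1/(16C_1)$. For every state $T$, every $j$ and every $s>0$, there is a term $c_j\in M_j(T)$ with $\kappa^j_{xy}(c_j)<s$ and $\kappa^j_{xz}(c_j)<s$ that satisfies at least one of
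$$\text{(a)}\ \ \kappa^j_{yz}(c_j)<s,\qquad\qquad\text{(b)}\ \ \mu^j_T(B(c_j,s))\ge\theta s^2 .$$

*Proof.* Omit $j$ and put $\sigma=\sigma(x,y,z)$. If all three error functions are less than $s$ at some point, then a nearby term satisfies (a). Assume there is no such point.

Consider the Lipschitz map $\Phi=(\kappa_{xz},\kappa_{xy})$ to the closed positive quadrant of $\mathbb R^2$. It sends $x$ to the origin, the side $xy$ into the horizontal axis, and the side $xz$ into the vertical axis. Since $\kappa_{yz}$ vanishes on the side $yz$, the image of that side avoids $[0,s)^2$. So the image of the boundary loop winds once around every point of $(0,s)^2$.

The multiplicity of the compactly supported planar current $\Phi_\#\sigma$ equals this winding number. Hence some $c\in\operatorname{spt}\sigma$ satisfies $\Phi(c)=(s/2,s/2)$. By assumption, $\kappa_{yz}(c)\ge s$. Thus $B(c,s/2)\subset U_T$, and in particular this ball misses all three sides.

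The function $m(t)=\|\sigma\|(\bar B(c,t))$ is positive for $t>0$. By (F) and fact 4, $m(t)\le C_1m'(t)^2$ for almost every $t<s/2$. Integrating the resulting lower bound for the derivative of the monotone function $\sqrt m$ gives $\mu_T(B(c,s/2))\ge\theta s^2$. Any term at distance less than $s/2$ from $c$ has the required properties and satisfies (b). ∎

Take $s=\sqrt{(1+A(T))/\theta}$. Then (b) is impossible for every $j$. Lemma 5 and (4) give a constant $C'$ such that every state satisfies
$$\operatorname{val}(T)\le C'(1+A(T))^{b/2},\qquad\text{where } b/2<1.\tag{5}$$

**Lemma 7 (moving a vertex to the core).** Let $T$ be a state, $s>0$ and $\rho=(L+1)s$. There is a state $T'$ such that:

1. $\operatorname{val}(T')\ge\operatorname{val}(T)$;
2. $\lambda:=A(T)-A(T')\ge0$;
3. for each $j$, if $h_j(T')\ge\rho$, then $m_j(T',\rho)\ge\theta s^2-\lambda$.

*Proof.* The terms $c_j$ of Lemma 6 define a point $c_n$ of $T_n$ that both sides at $x$ predict within $sr_n$. Put $x'=\gamma_x\pi_{sr_n}(\gamma_x^{-1}c_n)$.

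Condition by Lemma 4 so that $[x,y,z,x']$ is homogeneous. Then apply Lemma 1 to obtain a state $T'=[x',y,z]$ satisfying claim 1. The $j$-th model of the four points contains $M_j(T)$ and $M_j(T')$, and $d(x',c_j)\le Ls$ there. By (F),
$$\sigma(x',y,z)=\sigma(x,y,z)+\sigma(x',y,x)+\sigma(x',x,z).$$
By (E1), the function $\kappa^j_{x'y}$ vanishes on the convex hull of $x,x',y$. Likewise $\kappa^j_{x'z}$ vanishes on the convex hull of $x,x',z$. So the last two currents vanish on $U^j_{T'}$.

By (E2) and (E4), $U^j_{T'}\cap M_j(T)\subset U^j_T$. Hence $\mu^j_{T'}\le\mu^j_T$. This proves claim 2, and shows that each difference $\mu^j_T-\mu^j_{T'}$ has mass at most $\lambda$.

If $c_j$ satisfies (a), then $h_j(T')<s+Ls=\rho$. Otherwise it satisfies (b), and claim 3 follows from $B(c_j,s)\subset B(x',\rho)$. ∎

**Lemma 8 (the flip).** For every state $T$ there are states $T_1,T_2$ such that:

1. $\operatorname{val}(T_1)+\operatorname{val}(T_2)\ge2\operatorname{val}(T)$;
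2. $\lambda:=2A(T)-A(T_1)-A(T_2)\ge0$;
3. $h_j(T_1)\le h_j(T)$ for each $j$;
4. for each $j$ and $\rho>0$, if $h_j(T_1)\ge\rho$, then $m_j(T_1,\rho)\ge2m_j(T,\rho)-\lambda$.

*Proof.* Double each $T_n$ along $xy$. Condition by Lemma 4 to make $Q=[x,z,y,\tilde z]$ homogeneous. Then cut it into $T_1=[x,z,\tilde z]$ and $T_2=[y,z,\tilde z]$. Lemmas 3 and 4 give claim 1.

Fix $j$ and omit it from the notation. The two copies of $T$ give isometric embeddings $\iota,\tilde\iota:M(T)\to M(Q)$. Let $O_e\subset M(T)$ be the zero set of the original error function $\kappa_e$.

The two copies share $S_{xy}$, so they share every predictor from $S_{xy}$. Therefore
$$d(\iota p,\tilde\iota p)\le2\kappa_{xy}(p)\qquad(p\in M(T)).$$
In particular, $\iota=\tilde\iota$ on $O_{xy}$.

Let $\sigma=\sigma(x,y,z)$ in $M(T)$. In $M(Q)$, put $\sigma_1=\sigma(x,\tilde z,z)$ and $\sigma_2=\sigma(y,z,\tilde z)$. The currents $\sigma_1+\sigma_2$ and $\iota_\#\sigma-\tilde\iota_\#\sigma$ have the same boundary, so they are equal by (F).

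Split $\sigma$ into $\sigma_0=\sigma|_{U_T}$, the part $\sigma|_{O_{xy}}$, and a remainder supported in $O_{xz}\cup O_{yz}$. The two images of $\sigma|_{O_{xy}}$ cancel. Thus
$$\sigma_1+\sigma_2=\iota_\#\sigma_0-\tilde\iota_\#\sigma_0+\zeta,\tag{6}$$
where $\zeta$ is supported in the closed set
$$E=\iota(O_{xz}\cup O_{yz})\cup\tilde\iota(O_{xz}\cup O_{yz}).$$

We claim that $U_{T_1}$ misses $E\cup M(T_2)$. By (E3) and (E4), the error functions of the two old sides of $T_1$ vanish on $\iota(O_{xz})$ and $\tilde\iota(O_{xz})$ respectively. The new witness $R_1$ determines $T_2$, $S_{yz}$ and $S_{y\tilde z}$. So (E1), (E2) and (E4) give
$$\kappa_{R_1}=0\ \text{ on }M(T_2),\qquad \kappa_{R_1}\circ\iota\le\kappa_{yz},\qquad\kappa_{R_1}\circ\tilde\iota\le\kappa_{yz}.\tag{7}$$
This proves the claim. Symmetrically, $U_{T_2}$ misses $E\cup M(T_1)$. In particular, $U_{T_1}$ and $U_{T_2}$ are disjoint.

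Restricting (6) to these two sets gives
$$\sigma_i|_{U_{T_i}}=(\iota_\#\sigma_0-\tilde\iota_\#\sigma_0)|_{U_{T_i}}\qquad(i=1,2).$$
Consequently
$$\mu_{T_1}+\mu_{T_2}\le\iota_*\mu_T+\tilde\iota_*\mu_T.\tag{8}$$
Summing total masses over $j$ proves claim 2. It also shows that, for each $j$, the difference between the two sides of (8) has mass at most $\lambda$.

Claim 3 is (7) evaluated at $x$. Finally, suppose $\kappa_{R_1}(x)\ge\rho$. The function $\kappa_{R_1}$ is 1-Lipschitz and vanishes on $M(T_2)$, so $B(x,\rho)$ misses $M(T_2)$. Evaluating the two sides of (8) on this ball gives claim 4. ∎

## 5. Proof of Theorem A

Take a state with $\operatorname{val}\ge0$, and choose $\eta>0$ so that $\eta$ times its core area is at most $1/4$. Define
$$\Psi(T)=\operatorname{val}(T)-\eta A(T),\qquad\Psi^*=\sup_T\Psi(T),\qquad\operatorname{gap}(T)=\Psi^*-\Psi(T)\ge0.$$
Then $\Psi^*\ge-1/4$. By (5), $\Psi^*$ is finite, and there is $A_*<\infty$ such that
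$$\Psi(T)\ge-\tfrac12\ \Longrightarrow\ A(T)\le A_*.\tag{9}$$

Put
$$\rho=\frac1{4L},\qquad s=\frac{\rho}{L+1},\qquad a=\theta s^2.$$
Choose an integer $k\ge1$ with $2^{k-1}a>A_*$. Then choose $\varepsilon>0$ with
$$2^k\varepsilon\le\tfrac14,\qquad (k+1)\,\varepsilon/\eta\le a/2.$$

Let $T$ be a state with $\operatorname{gap}(T)\le\varepsilon$. Let $T^{(0)}$ be the state supplied by Lemma 7, with area loss $\lambda$. Then $\operatorname{gap}(T^{(0)})+\eta\lambda\le\varepsilon$. Hence, for each $j$,
$$h_j(T^{(0)})\ge\rho\ \Longrightarrow\ m_j(T^{(0)},\rho)\ge a-\varepsilon/\eta.\tag{10}$$

For $0\le i<k$, apply Lemma 8 to $T^{(i)}$. Let $T^{(i+1)}$ be the first of the two resulting states, and let $\lambda_i$ be the area loss. The second state has nonnegative gap, so claims 1 and 2 of Lemma 8 give
$$\operatorname{gap}(T^{(i+1)})+\eta\lambda_i\le2\operatorname{gap}(T^{(i)}).$$
By induction,
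$$\operatorname{gap}(T^{(i)})\le2^i\varepsilon,\qquad\lambda_i\le2^{i+1}\varepsilon/\eta.$$
In particular $\Psi(T^{(k)})\ge-1/2$. So $\operatorname{val}(T^{(k)})\ge-1/2$, and (9) gives $A(T^{(k)})\le A_*$.

Suppose that $h_j(T^{(k)})<\rho$ for every $j$. Then all three error functions are less than $\rho$ at the first vertex, in every factor. Lemma 5 would give $\operatorname{val}(T^{(k)})\le\psi(1/2)=-1$, which is false.

So $h_j(T^{(k)})\ge\rho$ for some $j$. By claim 3 of Lemma 8, $h_j(T^{(i)})\ge\rho$ for all $i\le k$. Claim 4 of Lemma 8 now gives, for $0\le i<k$,
$$2^{-(i+1)}m_j(T^{(i+1)},\rho)\ \ge\ 2^{-i}m_j(T^{(i)},\rho)-\varepsilon/\eta.$$
Together with (10), this yields
$$A(T^{(k)})\ \ge\ m_j(T^{(k)},\rho)\ \ge\ 2^k\big(a-(k+1)\varepsilon/\eta\big)\ \ge\ 2^{k-1}a\ >\ A_*,$$
a contradiction.

Thus the dyadic increments of $\Delta$ are bounded, and $\Delta(r)=O(\log r)$. Lemma 2 completes the proof. ∎

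## 6. Proofs of the corollaries

**Corollary B.** After passing to a subgroup of finite index, we may assume that the group preserves each factor. It then acts cocompactly on each factor. The factors are proper CAT(0) spaces with no three-dimensional flats. Lang and Schlichenmaier [LS, §§2–3] proved that Euclidean buildings and homogeneous Hadamard manifolds have finite Nagata dimension, and that finite products preserve this property. So Theorem A applies. ∎

**Corollary C.** Lafforgue [L2] proved the Baum–Connes conjecture for every group with RD that acts properly and isometrically on a uniformly locally finite, weakly geodesic, strongly bolic metric space. An orbit of a proper cocompact action on a CAT(0) space, with the induced metric, is such a space (see [KS, L2]). Apply this to $X$ with its $\ell^2$ product metric. Both RD and properness of the action pass to subgroups. ∎

**Corollary D.** Let $\Lambda$ be the subgroup. Choose a number field $F$ over which $G$ splits, an $F$-embedding $G\subset GL_m$, and a finite set $\Sigma$ of places containing the archimedean ones, such that $\Lambda\subset G(F)\cap GL_m(\mathcal O_\Sigma)$. The group $G_\Sigma=\prod_{v\in\Sigma}G(F_v)$ acts properly and cocompactly on a product $X$ of symmetric spaces and buildings of rank at most two.

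Suppose that $\gamma\in\Lambda$ moves some point of $X$ by at most $1$. Then $\gamma$ is conjugate in $G_\Sigma$ into a fixed compact set. Since $\mathcal O_\Sigma$ is discrete in $\prod_{v\in\Sigma}F_v$, the characteristic polynomial of $\gamma$ lies in a fixed finite set.

Choose a nonzero ideal of $\mathcal O_\Sigma$ modulo which no member of this set, other than $(t-1)^m$ itself, is congruent to $(t-1)^m$. Let $\Lambda_0\le\Lambda$ be the corresponding principal congruence subgroup. An element of $\Lambda_0$ that moves a point by at most $1$ is unipotent, and hence trivial. So $\Lambda_0$ acts uniformly properly on $X$. It has RD by Theorem A, and therefore so does its finite-index overgroup $\Lambda$. ∎
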